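\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Com}{\mathcal{C}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title[Krein trace formula]{Krein trace formula for commuting tuples of self-adjoint operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Lifshits--Krein trace formula for functions of any number of commuting self-adjoint operators. If two commuting $d$-tuples differ by trace class operators, then they admit spectral shift measures whose total variation is at most $C_d$ times the trace norm of the difference. No other assumption is made on the operators or on the perturbation. This answers a question of Aleksandrov, Peller and Potapov in every dimension, and gives a trace norm Lidskii inequality for joint eigenvalues.
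\end{abstract}
\maketitle

\section{Introduction}

The Lifshits--Krein trace formula says that if $A$ and $B$ are self-adjoint operators and $B-A$ is of trace class, then there is a function $\xi$ with $\|\xi\|_{L_1(\R)}\le\|B-A\|_1$ such that
\[
\Tr\big(f(B)-f(A)\big)=\int_{\R}f'(t)\xi(t)\,dt
\]
for all sufficiently regular $f$. It was proved by Krein in 1953 \cite{Kr}, and the exact class of admissible functions was found by Peller \cite{Pel}. For matrices, the bound on $\xi$ is the trace norm case of Lidskii's theorem \cite{Lid}.

Aleksandrov, Peller and Potapov \cite{APP} showed that no such formula exists for functions of non-commuting operators, and asked what happens for commuting ones. For $d$-tuples their question is stated in \cite[Section 1]{CGPU}. Let $A=(A_1,\dots,A_d)$ and $B=(B_1,\dots,B_d)$ be commuting self-adjoint tuples such that every $V_j=B_j-A_j$ is of trace class. Do there exist finite measures $\mu_j$ on $\R^d$ such that
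\begin{equation}\label{eq_trace}
\Tr\big(f(B)-f(A)\big)=\sum_{j=1}^d\int_{\R^d}\partial_jf\,d\mu_j\,?
\end{equation}

Skripka \cite{Sk} obtained trace formulas for analytic functions of certain tuples of contractions. Chattopadhyay, Giri, Pradhan and Usachev \cite{CGPU} proved \eqref{eq_trace} when $V_1,\dots,V_d$ commute with each other, that is, when the whole segment from $A$ to $B$ consists of commuting tuples. In this paper we prove \eqref{eq_trace} for every $d$ with no additional hypothesis (Theorem~\ref{main}).

For matrices it follows that the joint eigenvalues of $A$ and $B$ can be matched with total displacement at most $C_d\sum_j\|V_j\|_1$ (Theorem~\ref{matching}). For normal matrices, the analogous bounds in the Hilbert--Schmidt and operator norms are classical \cite{HW,BDM}, while Lidskii's theorem with constant one is false \cite{Sun}.

Our problem is related to the treatment of Fuglede's theorem by Potapov, Sukochev, Tomskova and Zanin \cite{PSTZ}. There the commutators with a normal operator and with its adjoint are linked by a multiplier which records the direction of the chord between two eigenvalues. Conjugation by a unitary group turns such multipliers into convolutions. A lacunary spectrum, whose chords turn from one scale to the next, then shows that the multiplier is unbounded on the trace class. In the same way, for Lipschitz $f$ the operator $f(B)-f(A)$ obeys only a weak type estimate \cite{CSZ}, so \eqref{eq_trace} has to come from cancellation in the trace.

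In our setting, too, turning costs trace norm. Hence, if \emph{all} the commutators are of trace class, then at most scales the spectrum must look like a superposition of straight lines. We measure the deviation from lines by a square function, and write the trace as an integral of products of two such deviations.

Several ideas are borrowed. The pencil \eqref{eq_pencil} is a form of the identities of Liv\v{s}ic's theory of commuting non-self-adjoint operators \cite{LKMV}. Square functions measuring flatness come from quantitative rectifiability \cite{DS}, and Lemma~\ref{lem_square} is a matrix relative of Dorronsoro's theorem \cite{Dor}. Extracting them from exact identities is in the spirit of \cite{MV}, and summing the defects of a monotone quantity over scales is in the spirit of \cite{CKN}.

The results are stated in Section~\ref{sec_main}, where they are reduced to one inequality for matrices. Its proof has four parts: comparison of different scales (Section~\ref{sec_comp}), approximate commutativity (Section~\ref{sec_comm}), the square function estimate (Section~\ref{sec_square}) and the trace estimate (Section~\ref{sec_trace}).

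\section{Preliminaries}

\subsection*{Notation}
We write $\|\cdot\|$, $\|\cdot\|_1$ and $\|\cdot\|_2$ for the operator, trace and Hilbert--Schmidt norms. Self-adjoint operators are said to commute if their spectral measures do. We assume $d\ge2$. We set $Q=[-1,1)^d$, and $\B_r$ is the closed ball of radius $r$ centred at $0$. The letter $C$ denotes constants depending only on $d$ and on fixed auxiliary functions. A constant $C_\lambda$ may also depend on $\lambda$.

By Fourier series, a smooth function of several groups of variables is, on a compact set, a rapidly convergent sum of products of smooth functions of the separate groups. Multilinear estimates involving finitely many derivatives therefore pass from products to general smooth functions. We call this \emph{separation of variables}.

\subsection*{Commutators and windows}
Let $x=(x_1,\dots,x_d)$ be real diagonal matrices. We label the basis vectors by their joint eigenvalues $a,b\in\R^d$, repeated according to multiplicity, and always write $k=a-b$. A function $h$ on $\R^d$ is identified with the matrix $h(x)$. Let $X$ be a Hermitian matrix and put $T_j=\mathrm i[x_j,X]$. Since $(T_j)_{ab}=\mathrm ik_jX_{ab}$, we have
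\begin{equation}\label{eq_fuglede}
k_i(T_j)_{ab}=k_j(T_i)_{ab}.
\end{equation}
For $d=2$ this is the relation between the two commutators used in \cite{PSTZ}. We write $|T_{ab}|^2=\sum_j|(T_j)_{ab}|^2$. In Sections~\ref{sec_comp}--\ref{sec_trace} we fix $x$, $X$ and a real function $f$ such that
\begin{equation}\label{eq_norm}
\|X\|\le1,\qquad \Tr\Big(\sum_jT_j^2\Big)^{1/2}\le1,\qquad \Lip(f)\le1 .
\end{equation}

Equip the group of similarities $g(u)=z+tOu$, where $z\in\R^d$, $t>0$ and $O$ is orthogonal, with the measure $dm=t^{-d}dz\,dt\,dO$. If $g_0$ has ratio $\lambda$ and $a\ne b$, then changes of variables give
\begin{gather}
\int F(gg_0)\,dm(g)=\lambda^{d-1}\int F\,dm,\label{eq_shift}\\
\int\mathcal K(g^{-1}a,g^{-1}b)\,dm(g)=c_d|a-b|\iint\frac{\mathcal K(u,v)}{|u-v|^{d+1}}\,du\,dv,\qquad c_d>0.\label{eq_average}
\end{gather}

\emph{Passing to the window $g$} means compressing $X$ to the span of the basis vectors with $a\in g(Q)$, replacing $x$ by $g^{-1}(x)$, and replacing $f$ by $(f\circ g-f(z))/t$. Unless stated otherwise, all formulas below are written in a window, and $g$ is suppressed. In a window, $x_j$, $T_j$ and $f(x)$ have norm at most $C$.

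Put $R=(\sum_jT_j^2)^{1/2}$. Let $G$ be its range, and regard $K=R^{1/2}$ as a map from $G$ to the space of the window. Denote the rows of $K$ by $K_a$, and set
\[
W_a=K_a^*K_a,\qquad W(h)=K^*hK=\sum_ah(a)W_a .
\]
If $|h|\le\theta$, then H\"older's inequality gives, for any matrices $U,U'$,
\begin{equation}\label{eq_holder}
\|UW(h)U'^*\|_2^2\le\|UW(\theta)U^*\|_2\,\|U'W(\theta)U'^*\|_2 .
\end{equation}

By polar decomposition, $T_j=Y_jR$ with $\sum_jY_j^*Y_j=1$. The matrices $T_j$ and $x_iT_j-x_jT_i$ are Hermitian, and their squares are at most $2R^2$. The square root is operator monotone, so
\[
T_j=K\sigma_jK^*,\qquad x_iT_j-x_jT_i=K\gamma_{ij}K^*,
\]
where $\sigma_j,\gamma_{ij}$ are Hermitian operators on $G$ of norm at most $2$. As $K^*$ is onto $G$, we obtain $Y_jK=K\sigma_j$ and
\begin{equation}\label{eq_pencil}
K_a\,y_{ij}(a)=0,\qquad\text{where}\quad y_{ij}(a)=a_i\sigma_j-a_j\sigma_i-\gamma_{ij}.
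\end{equation}
We shall use the notation
\[
\Phi(F)=\sum_j\sigma_jF\sigma_j,\quad N(\varphi)=\sum_jW(\partial_j\varphi)\sigma_j,\quad \Com(h)=\Big(\sum_j\|[\sigma_j,W(h)]\|_2^2\Big)^{1/2}.
\]

We have $\|R\|_2\le\Tr R\le1/t$, and $R=0$ unless the window contains two distinct joint eigenvalues. Hence
\begin{equation}\label{eq_finite}
\int\|R\|_2^2\,dm<\infty.
\end{equation}
This bound is not uniform, and serves only to justify absorption arguments.

The letter $\delta$ denotes a non-negative function of $g$ with $\int\delta^2dm\le C$. It will be enlarged finitely many times. We write $F\approx F'$ if $\|F-F'\|_2\le C\delta$. Here, and in the symbol $O(\delta^2)$, the constant is controlled by finitely many derivatives of the smooth functions involved and by the Lipschitz norms of the others.

\subsection*{Weyl calculus}
Let $\ell=(\ell_\alpha)$ be the tuple formed by the $\sigma_j$ and the $\gamma_{ij}$, $i<j$. We use the same letters for the coordinates of the corresponding Euclidean space. The Weyl calculus \cite{And} is the linear map $c\mapsto\widehat c$ which sends the function $e^{\mathrm i\xi\cdot\ell}$ to the matrix $e^{\mathrm i\xi\cdot\ell}$. By the Paley--Wiener theorem it is supported in a fixed cube. Thus $\widehat c$ is defined for every smooth $c$, and $\|\widehat c\|$ is bounded by finitely many derivatives of $c$ near this cube. If $c$ is real, then $\widehat c$ is Hermitian. Also $\widehat1=1$ and $\widehat{\ell_\alpha}=\ell_\alpha$.

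\section{Main results}\label{sec_main}

\begin{defi}
Let $A$ and $B$ be commuting $d$-tuples of self-adjoint operators, possibly unbounded, such that $B_j=A_j+V_j$ with $V_j$ of trace class. Finite real measures $\mu_1,\dots,\mu_d$ are called spectral shift measures for $(A,B)$ if \eqref{eq_trace} holds for every function $f(u)=\int e^{\mathrm i\xi\cdot u}d\rho(\xi)$, where $\rho$ is a complex measure with $\int(1+|\xi|)\,d|\rho|<\infty$.
\end{defi}

\begin{thm}\label{matrix}
Let $A$ and $B$ be commuting $d$-tuples of Hermitian matrices, possibly of different sizes. For every rectangular matrix $Z$ and every real Lipschitz function $f$ on $\R^d$,
\[
\big|\Tr\big(Z^*(f(B)Z-Zf(A))\big)\big|\le C_d\Lip(f)\,\|Z\|\sum_{j=1}^d\|B_jZ-ZA_j\|_1 .
\]
\end{thm}

\begin{proof}
Put $x=B\oplus A$ and $X=\left(\begin{smallmatrix}0&Z\\Z^*&0\end{smallmatrix}\right)$, and let $\Pi$ be the projection onto the first summand. The trace in question equals $\sum_{a,b}\Pi_{aa}|X_{ab}|^2(f(a)-f(b))$. Moreover, $\Tr(\sum_jT_j^2)^{1/2}\le2\sum_j\|B_jZ-ZA_j\|_1$. After rescaling $Z$, $x$ and $f$ so that \eqref{eq_norm} holds, the assertion becomes Lemma~\ref{lem_final}.
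\end{proof}

\begin{thm}\label{main}
Any two commuting self-adjoint $d$-tuples with trace class differences $V_j$ have spectral shift measures such that
\[
\sum_{j=1}^d\|\mu_j\|\le C_d\sum_{j=1}^d\|V_j\|_1 .
\]
\end{thm}

\begin{proof}
For bounded Lipschitz $f$, Theorem~\ref{matrix} extends to arbitrary commuting self-adjoint tuples and trace class $Z$. Indeed, first compress $Z$ by spectral projections of bounded sets. Next approximate $A$ and $B$ in norm by tuples with finite spectrum. Finally compress by finite rank projections commuting with these tuples. Since $Z$ is of trace class, the inequality survives each limit.

Put $\alpha_s(S)=e^{\mathrm is\cdot B}Se^{-\mathrm is\cdot A}$ for $s\in\R^d$. By Duhamel's formula,
\begin{equation}\label{eq_duhamel}
e^{\mathrm i\xi\cdot B}-e^{\mathrm i\xi\cdot A}=\mathrm i\int_0^1\alpha_{r\xi}(\xi\cdot V)\,dr\;e^{\mathrm i\xi\cdot A}.
\end{equation}
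Let $P_n$ be the average of $\alpha_s$ against the centred Gaussian of variance $n$, and let $Z=1-P_n(1)$. Then $\|Z\|\le2$, the operator $Z$ is of trace class by \eqref{eq_duhamel}, and $B_jZ-ZA_j=(1-P_n)V_j$. Let $f$ be a real Schwartz function and $S=f(B)-f(A)$. We have $\Tr(Z^*(f(B)Z-Zf(A)))=\Tr((1-P_n)^2S)$, and so
\[
|\Tr S|\le C\Lip(f)\sum_j\|V_j\|_1+3\|P_nS\|_1 .
\]
For fixed $s$, the norm of $P_n\alpha_s-P_n$ on the trace class tends to $0$. By \eqref{eq_duhamel} and dominated convergence, $\|P_nS-\sum_jP_n(V_j)\,\partial_jf(A)\|_1\to0$. Therefore $|\Tr S|\le C\|\nabla f\|_\infty\sum_j\|V_j\|_1$.

The Hahn--Banach and Riesz theorems now give measures with the required bound such that \eqref{eq_trace} holds for Schwartz functions. For $f(u)=e^{\mathrm i\xi\cdot u}$, both sides of \eqref{eq_trace} are continuous in $\xi$. They agree as distributions, hence everywhere. It remains to integrate against $\rho$.
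\end{proof}

Taking $Z=1$ in Theorem~\ref{matrix}, and applying Kantorovich--Rubinstein duality and Birkhoff's theorem, we obtain the following.

\begin{thm}\label{matching}
Let $A$ and $B$ be commuting $d$-tuples of Hermitian $n\times n$ matrices. Their joint eigenvalues can be listed as $a^1,\dots,a^n$ and $b^1,\dots,b^n$ so that
\[
\sum_{i=1}^n|a^i-b^i|\le C_d\sum_{j=1}^d\|A_j-B_j\|_1 .
\]
\end{thm}

\section{Proof of the comparison estimates}\label{sec_comp}

In this section we show that little trace norm is lost when a window is cut into pieces, and use this to compare different windows.

For $P\subset Q$, let $R_P$, $K_P$, $\sigma^P$, $Y^P$ be built from the compressions $1_PT_j1_P$. For a finite partition $\mathcal P$ of $Q$ put
\[
\Delta_{\mathcal P}=\Tr R-\sum_{P\in\mathcal P}\Tr R_P .
\]
Since $\Tr R$ is the trace norm of the column $(T_j)$, this is non-negative and increases under refinement. We write $\Delta_n$ for the partition into dyadic cubes of generation $n$, and $\Delta_P$ for the partition $\{P,Q\setminus P\}$.

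\begin{lem}\label{lem_defect}
We have $\int\Delta_n\,dm\le Cn$. For every cube $P\subset Q$, of any orientation, $\int\Delta_P\,dm\le C$.
\end{lem}

\begin{proof}
Let $\mu(t)=t^{1-d}\iint\Tr R\,dz\,dO$. Translates of a window tile $\R^d$, so $\mu\le2^d$ by \eqref{eq_norm}. Hence
\[
\int\Delta_n\,dm=\int_0^\infty\big(\mu(t)-\mu(2^{-n}t)\big)\frac{dt}t\le2^dn\log2 .
\]
Now take the maximal dyadic cubes contained in $P$ or in $Q\setminus P$. Those of generation $n$ fill a fraction $w_n\le C2^{-n}$ of $Q$, and $\sum w_n=1$. Refining to these cubes, the same computation gives $\int\Delta_P\,dm\le C\sum nw_n\le C$.
\end{proof}

\begin{lem}\label{lem_polar}
Let $Y_j'=\bigoplus_{P\in\mathcal P}Y_j^P$ and $\Delta=\Delta_{\mathcal P}$. Then
\begin{equation}\label{eq_polar}
\sum_j\|Y_j'K-K\sigma_j\|_2^2=2\Delta .
\end{equation}
For each $P\in\mathcal P$ there are contractions $U,U'$ such that
\begin{equation}\label{eq_bures}
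\|1_PK-K_PU\|_2\le\sqrt{2\Delta},\qquad\|K_P-1_PKU'\|_2\le\sqrt{2\Delta}.
\end{equation}
\end{lem}

\begin{proof}
For \eqref{eq_polar}, expand the square and use $\sum_j\Tr(Y_j'^*T_j)=\sum_P\Tr R_P$.

Put $L=\sum_j(Y_j^P)^*1_PK\sigma_j$. Then $L(1_PK)^*=R_P$, and $\|L-1_PK\|_2\le\sqrt{2\Delta}$ by \eqref{eq_polar}. The matrices $L_\pm=(L\pm1_PK)/2$ satisfy $L_+L_+^*=K_PK_P^*+L_-L_-^*$. Hence $L_+=K_PU+L_-U''$ and $K_P=L_+U'$ for some contractions $U,U',U''$. Since $1_PK=L_+-L_-$, this gives \eqref{eq_bures}.
\end{proof}

Let $D^{lij}$ be the matrix whose rows are $K_a\sigma_ly_{ij}(a)$.

\begin{lem}\label{lem_three}
\textup{(i)} $\Phi(W(h))\approx W(h)$ for every Lipschitz function $h$.

\textup{(ii)} $D^{lij}\approx0$.

\textup{(iii)} Let $g_0$ have ratio $\lambda$, and suppose that $P=g_0(Q)\subset Q$. If $h$ is continuous and supported in $\B_1$, then
\[
\big|\Com^g(h\circ g_0^{-1})-\lambda\,\Com^{gg_0}(h)\big|\le C\|h\|_\infty\Delta_P(g)^{1/2},
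\]
where the superscript indicates the window.
\end{lem}

\begin{proof}
(i). If $h$ is constant on the dyadic cubes of generation $n$, then it commutes with the corresponding $Y_j'$, so that $\sum_j(Y_j'K)^*hY_j'K=W(h)$. By \eqref{eq_polar}, $\|(1-\Phi)W(h)\|_2\le C\|h\|_\infty\Delta_n^{1/2}$. A Lipschitz function is a sum of such functions with sup norms $O(2^{-n})$. By Lemma~\ref{lem_defect}, $\sum2^{-n}\Delta_n^{1/2}$ is bounded in $L_2(m)$.

(ii). Put $S(Y)=[x_i,Y_l]Y_j-[x_j,Y_l]Y_i$. From $K\sigma_l=Y_lK$ and \eqref{eq_pencil} we get $D^{lij}=S(Y)K$. In particular $\|D^{lij}\|_2^2=O(t^{-3})$, with a non-uniform constant, so that $\int\|D^{lij}\|_2^2dm$ is finite.

Take $Y'$ for the dyadic partition of generation one. By \eqref{eq_polar}, the same computation gives $\|D^{lij}-S(Y')K\|_2\le C\Delta_1^{1/2}$. Thus, by \eqref{eq_bures},
\[
\|D^{lij}\|_2\le\Big(\sum_P\|S(Y^P)K_P\|_2^2\Big)^{1/2}+C\Delta_1^{1/2}.
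\]
Here $S(Y^P)K_P$ is $2^{-3/2}$ times the matrix $D^{lij}$ of the window corresponding to $P$. By \eqref{eq_shift}, the integral of the sum is $2^d2^{-3}2^{1-d}=\frac14$ times $\int\|D^{lij}\|_2^2dm$, and it can be absorbed.

(iii). Let $h'=h\circ g_0^{-1}$ and $S_j=(Y_j^P)^*h'-h'Y_j^P$. By \eqref{eq_polar}, $[\sigma_j,W(h')]$ equals $K^*S_jK$ up to the stated error, while $[\sigma_j^P,K_P^*h'K_P]=K_P^*S_jK_P$. Compare these in both directions by \eqref{eq_bures}. Finally, $K_P=\lambda^{1/2}K^{gg_0}$, and $\sigma^P$ is a rotation of $\sigma^{gg_0}$.
\end{proof}

\section{Proof of approximate commutativity}\label{sec_comm}

In this section we show that the $\ell_\alpha$ behave like the Pl\"ucker coordinates of a line carrying the measure $W$. Put
\[
e(a,b)=\re\sum_j\Tr\big([\sigma_j,W_a]^*[\sigma_j,W_b]\big).
\]
This kernel is positive semidefinite, and $\Com(h)^2=\sum_{a,b}h(a)h(b)e(a,b)$ for real $h$. The next lemma says that, up to small errors, it is non-positive off the diagonal.

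\begin{lem}\label{lem_pointwise}
Let $D^i=\sum_jD^{jij}$. If $k=a-b\ne0$, then
\[
e(a,b)\le\frac2{|k|^2}\re\sum_ik_iD^i_aW_bK_a^*+\Tr\big((1-\Phi)W_a\cdot(1-\Phi)W_b\big).
\]
\end{lem}

\begin{proof}
Let $M_{ij}=K_a\sigma_i\sigma_jK_b^*$. Expanding the traces, we find
\begin{gather*}
e(a,b)=2\re\Big(\overline{R_{ab}}\sum_jM_{jj}\Big)-2|T_{ab}|^2,\\
\Tr\big((1-\Phi)W_a\cdot(1-\Phi)W_b\big)=|R_{ab}|^2-2|T_{ab}|^2+\sum_{i,j}|M_{ij}|^2 .
\end{gather*}
We have $|k|^2\sum_j\sigma_j^2=(k\cdot\sigma)^2+\sum_{i,j}k_i\sigma_j(k_i\sigma_j-k_j\sigma_i)$. Also $k_i\sigma_j-k_j\sigma_i=y_{ij}(a)-y_{ij}(b)$ and $y_{ij}(b)K_b^*=0$. Hence
\[
\sum_jM_{jj}=M+|k|^{-2}\sum_ik_iD_a^iK_b^*,\qquad M=|k|^{-2}\sum_{i,j}k_ik_jM_{ij}.
\]
It remains to use $\overline{R_{ab}}=K_bK_a^*$ and $2\re(\overline{R_{ab}}M)\le|R_{ab}|^2+\sum|M_{ij}|^2$.
\end{proof}

\begin{lem}\label{lem_smooth}
If $\varphi$ is smooth and supported in $\B_{3/4}$, then $[\sigma_j,W(\varphi)]\approx0$ and $N(\varphi)\approx0$.
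\end{lem}

\begin{proof}
Let $\nu=d+1$, and let $\mathcal F$ be the set of real functions supported in $\B_1$ with $C^\nu$ norm at most $1$. Put $\E(\varphi)=\int\Com(\varphi)^2dm$ and $\E_*=\sup_{\mathcal F}\E$. This is finite by \eqref{eq_finite}.

For real $\varphi$ supported in $\B_1$ we have
\[
\Tr N(\varphi)^2=\sum_{a,b}|X_{ab}|^2\,(k\cdot\nabla\varphi(a))\,(k\cdot\nabla\varphi(b)).
\]
The integral of this in $g$ is zero. Indeed, apply \eqref{eq_average} in polar coordinates $v=u-rn$, $r\in\R$, and note that $\int n\cdot\nabla\varphi(u-rn)\,dr=0$. Since $\|N\|_2^2=\re\Tr N^2+\frac12\|N-N^*\|_2^2$, we obtain
\begin{equation}\label{eq_N}
\int\|N(\varphi)\|_2^2\,dm\le C\E_*\|\varphi\|_{C^{\nu+1}}^2 .
\end{equation}
It therefore suffices to prove that $\E_*\le C$. Expanding $\varphi$ in a Fourier series, multiplied by a fixed cut-off, then gives one function $\delta$ for all $\varphi$.

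By Lemmas~\ref{lem_defect} and \ref{lem_three}(iii) and by \eqref{eq_shift},
\begin{equation}\label{eq_rescale}
\big|\E(h\circ g_0^{-1})^{1/2}-\lambda^{(d+1)/2}\E(h)^{1/2}\big|\le C\|h\|_\infty .
\end{equation}
If $\varphi\in\mathcal F$, then $\varphi(2\,\cdot)$ is a difference of non-negative functions in $C\mathcal F$. Hence $\E_*\le C+C\sup\{\E(\varphi):0\le\varphi\in\mathcal F\}$.

Fix $0\le\varphi\in\mathcal F$ and a small $\lambda>0$. Put $\varphi_{z,O}(u)=\varphi(O^{-1}(u-z)/\lambda)$. Take a smooth probability density $\chi$ supported in $\B_{1/2}$. By \eqref{eq_rescale},
\[
\tfrac12\E(\varphi)-C_\lambda\le\lambda^{-d-1}\iiint\sum_{a,b}\chi(z)\varphi_{z,O}(a)\varphi_{z,O}(b)\,e(a,b)\,dz\,dO\,dm .
\]
Let $\theta$ be a smooth real radial function supported in $\B_1$ with $\int\theta^2=1$, and put
\[
\eta(k)=\lambda^{-2d}\int\theta\Big(\frac{a-z'}{\lambda^2}\Big)\theta\Big(\frac{b-z'}{\lambda^2}\Big)dz'.
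\]
This function is smooth and radial, and $\eta\le\eta(0)=1$. Split the triple integral, with its factor $\lambda^{-d-1}$, as $I_1+I_2+I_3$ according to
\[
\chi(z)=\big(\chi(z)-\chi(a)\big)+\chi(a)\eta(k)+\chi(a)\big(1-\eta(k)\big).
\]

The function $(\chi(z)-\chi)\varphi_{z,O}$ is a rescaling, with ratio $\lambda$, of an element of $C\lambda\mathcal F$. By the Cauchy--Schwarz inequality and \eqref{eq_rescale}, $|I_1|\le C\lambda\E_*+C_\lambda$. The functions of $a$ and of $b$ which occur in $I_2$ are rescalings, with ratio $\lambda^2$, of elements of $C\mathcal F$. They vanish unless $|z-z'|\le2\lambda$. Thus
\[
|I_2|\le C\lambda^{-d-1}\lambda^{-2d}\lambda^d\lambda^{2(d+1)}\E_*+C_\lambda=C\lambda\E_*+C_\lambda .
\]

After integration in $z$ and $O$, the kernel in $I_3$ becomes $\chi(a)|k|^2\psi(k)$. Here $\psi\ge0$ is radial and supported in $\B_{2\lambda}$, and $\|\psi\|_{C^{2\nu}}\le C_\lambda$. Apply Lemma~\ref{lem_pointwise}. Since the kernel is an integral of products of Lipschitz functions, the term containing $1-\Phi$ contributes at most $C_\lambda$, by Lemma~\ref{lem_three}(i). Therefore
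\[
I_3\le C_\lambda+2\re\int\sum_{a,i}\chi(a)D_a^i(Z_a^i)^*dm,\qquad Z_a^i=\sum_bk_i\psi(k)K_aW_b .
\]
As $\psi$ is radial, $k\psi(k)=\nabla\Psi(k)$ for some $\Psi\in C^{2\nu+1}$ supported in $\B_{2\lambda}$. By \eqref{eq_fuglede}, $k_iK_a\Phi(W_b)=K_a\sigma_iW_b\,(k\cdot\sigma)$. With $\Psi_a(b)=\Psi(a-b)$, it follows that
\[
Z_a^i=-K_a(1-\Phi)W(\partial_i\Psi_a)-K_a\sigma_iN(\Psi_a).
\]
For $a\in\B_{1/2}$, write $\Psi_a(b)=\int\widetilde\Psi(\xi)e^{\mathrm i\xi\cdot a}\chi_0(b)e^{-\mathrm i\xi\cdot b}d\xi$ with a fixed cut-off $\chi_0$ supported in $\B_1$. Since $\nu>d$, we have $\int|\widetilde\Psi|(1+|\xi|)^{\nu+1}d\xi\le C_\lambda$. Lemma~\ref{lem_three}(i),(ii) and \eqref{eq_N} now give $I_3\le C_\lambda(1+\E_*^{1/2})$.

Altogether, $\E_*\le C\lambda\E_*+C_\lambda(1+\E_*^{1/2})$. We choose $\lambda$ with $C\lambda\le\frac12$ and conclude that $\E_*\le C$.
\end{proof}

Let $\Sigma$ be the manifold of pairs $(a,\ell)$ such that $|\sigma|=1$ and all $y_{ij}(a)$ vanish. We identify it with $\R^d\times S^{d-1}$. On $\Sigma$, the vector $\ell$ consists of the Pl\"ucker coordinates of the line through $a$ with direction $\sigma$. For a smooth function $\Psi(a,\ell)$ put
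\[
W_h[\Psi]=\sum_ah(a)W_a\,\widehat{\Psi(a,\cdot)}.
\]

\begin{lem}\label{lem_calculus}
Let $h=1$. Let $\varphi(a)$ and $\Psi(a,\ell)$ be smooth and vanish for $a\notin\B_{3/4}$, and let $F=W(h\varphi)$.

\textup{(i)} For smooth $c,c'$ we have $[\widehat c,F]\approx0$, $F[\ell_\alpha,\ell_\beta]\approx0$ and $F\widehat c\,\widehat{c'}\approx F\widehat{cc'}$.

\textup{(ii)} If $\Psi$ vanishes on $\Sigma$, then $W_h[\Psi]\approx0$.
\end{lem}

\begin{proof}
(i). By \eqref{eq_pencil},
\begin{equation}\label{eq_gamma}
W(\varphi)\gamma_{ij}=W(x_i\varphi)\sigma_j-W(x_j\varphi)\sigma_i .
\end{equation}
Together with its adjoint and Lemma~\ref{lem_smooth}, this gives $[\ell_\alpha,F]\approx0$. Hence $[e^{\mathrm i\xi\cdot\ell},F]\approx0$ with constant $O(|\xi|)$, and so $[\widehat c,F]\approx0$. Again by \eqref{eq_pencil},
\[
\sigma_jN(x_i\varphi)-\sigma_iN(x_j\varphi)-\gamma_{ij}N(\varphi)=\sigma_jF\sigma_i-\sigma_iF\sigma_j .
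\]
Thus $F[\sigma_i,\sigma_j]\approx0$. Taking the commutator of \eqref{eq_gamma} first with $\sigma$ and then with $\gamma$, we get $F[\ell_\alpha,\ell_\beta]\approx0$ in all cases. For $U=\xi\cdot\ell$ and $U'=\xi'\cdot\ell$,
\begin{multline}\label{eq_BCH}
e^{\mathrm iU}e^{\mathrm iU'}-e^{\mathrm i(U+U')}\\=-\int_0^1\!\!\int_0^re^{\mathrm irU}e^{\mathrm isU'}[U,U']e^{\mathrm i(r-s)U'}e^{\mathrm i(1-r)(U+U')}ds\,dr .
\end{multline}
This yields the last relation.

(ii). By Hadamard's lemma, $\Psi=\sum y_{ij}(a)\Psi_{ij}+(|\sigma|^2-1)\Psi_0$ with smooth coefficients. Separate the variables and apply (i). The first terms are handled by \eqref{eq_pencil}, and the last one by $F\sum_j\sigma_j^2\approx\Phi(F)\approx F$.
\end{proof}

\begin{lem}\label{lem_rough}
Lemma~\ref{lem_calculus} holds for every real Lipschitz function $h$, with $\B_{1/2}$ in place of $\B_{3/4}$.
\end{lem}

\begin{proof}
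Let $\epsilon(g)$ be the supremum of $\Com(h)$ over real $h$ supported in $\B_{1/2}$ with $\Lip(h)\le1$. By \eqref{eq_finite}, $\epsilon\in L_2(m)$. We first show that $\int\epsilon^2dm\le C$.

Fix a small $\lambda$. Mollify $h$ at scale $\lambda$, and split the remainder by a partition of unity. This gives $h=h_0+\sum_{i\ge1}h_i$, where the derivatives of $h_0$ are bounded in terms of $\lambda$, and $h_i(u)=\lambda\widetilde h_i((u-z_i)/\lambda)$. The points $z_i\in\B_{2/3}$ lie on a lattice with mesh comparable to $\lambda$. Each $\widetilde h_i$ is supported in $\B_{1/2}$, and $\Lip(\widetilde h_i)\le C$. Let $g_i(u)=z_i+\lambda u$. By Lemma~\ref{lem_three}(iii),
\begin{equation}\label{eq_piece}
\Com(h_i)\le C\lambda^2\epsilon(gg_i)+C\Delta_{g_i(Q)}^{1/2}.
\end{equation}

Choose smooth $\theta_i\ge|h_i|$ supported in $z_i+\B_\lambda$. Let $|y|$ be the Euclidean norm of $(y_{ij})_{i<j}$. Choose smooth functions $0\le c_i(\ell)\le1$ which equal $1$ when $|\sigma|=1$ and $|y(z_i)|\le\lambda$, and vanish unless $|\sigma|\ge\frac12$ and $|y(z_i)|\le2\lambda$. Then $(1-c_i)\theta_i$ vanishes on $\Sigma$. For fixed $\ell$, the points $z_i$ with $c_i(\ell)\ne0$ lie within $8\lambda$ of a line. So $s=\sum c_i^2\le C_0/\lambda$.

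Put $S=\sum\widehat{c_i}^{\,2}$ and $J_i=\phi(S)\widehat{c_i}$, where $0\le\phi\le1$ is smooth, equals $1$ on $[0,C_0/\lambda]$ and is supported in $[-1,2C_0/\lambda]$. Then $\sum J_iJ_i^*\le2C_0/\lambda$. Differentiating $e^{-\mathrm irS}\widehat{e^{\mathrm irs}}W(\theta_i)$ in $r$ and using Lemma~\ref{lem_calculus}, we get $e^{\mathrm irS}W(\theta_i)\approx\widehat{e^{\mathrm irs}}W(\theta_i)$, with a constant polynomial in $r$. Hence $\phi(S)W(\theta_i)\approx W(\theta_i)$. It follows that
\[
(1-J_i)W(\theta_i)\approx0,\qquad(1-J_i)\sigma_jW(\theta_i)\approx0,
\]
with constants depending on $\lambda$.

For $H_i=[\sigma_j,W(h_i)]$ write
\[
H_i=J_iH_i+(1-J_i)H_iJ_i^*+(1-J_i)H_i(1-J_i)^* .
\]
By \eqref{eq_holder}, the last term has norm at most $C_\lambda\delta$. By the Cauchy--Schwarz inequality, the sum over $i$ of the first two terms has norm at most $C\lambda^{-1}(\sum\|H_i\|_2^2)^{1/2}$. Using \eqref{eq_piece}, \eqref{eq_shift} and Lemma~\ref{lem_smooth} for $h_0$, we obtain
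\[
\int\epsilon^2dm\le C\lambda^{-2}\lambda^4\lambda^{-d}\lambda^{d-1}\int\epsilon^2dm+C_\lambda=C\lambda\int\epsilon^2dm+C_\lambda .
\]
This proves the claim, and we add $\epsilon$ to $\delta$.

Now let $F=W(h\varphi)$ with real $\varphi$. By the claim and \eqref{eq_gamma}, $[\ell_\alpha,F]\approx0$. Let $U=\mathrm i[\ell_\alpha,\ell_\beta]$, and take a smooth $\theta\ge|h\varphi|$ supported in $\B_{3/4}$. Then $\|UF\|_2^2=\Tr(UFUF)+\frac12\|[U,F]\|_2^2$. By \eqref{eq_holder},
\[
|\Tr(UFUF)|\le\big\||U|^{1/2}W(\theta)|U|^{1/2}\big\|_2^2\le\|UW(\theta)\|_2^2\le C\delta^2 .
\]
So $F[\ell_\alpha,\ell_\beta]\approx0$. The rest of the proof of Lemma~\ref{lem_calculus} applies without change.
\end{proof}

\section{Proof of the square function estimate}\label{sec_square}

In this section we show that, in most windows, $f$ is almost affine along the lines found above. For this we need a calculus for traces with errors $O(\delta^2)$.

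Let $h,h'$ be real Lipschitz functions. For a real smooth function $\Psi(a,b,\ell)$ which vanishes unless $a,b\in\B_{1/2}$, put
\[
\omega(\Psi)=\sum_{a,b}h(a)h'(b)\re\Tr\big(\widehat{\Psi(a,b,\cdot)}W_aW_b\big).
\]
By a \emph{Jordan polynomial} we mean a matrix obtained from matrices $\widehat c$, with real $c$, by real linear combinations and products $U\circ U'=\frac12(UU'+U'U)$. Its \emph{symbol} is the same expression in the functions $c$.

\begin{lem}\label{lem_second}
\textup{(i)} Let $F=W(h\varphi)$ and $F'=W(h'\varphi')$, where $\varphi,\varphi'$ are real, smooth and supported in $\B_{1/2}$. If $U,U'$ are Jordan polynomials with symbols $u,u'$, then
\[
\re\Tr(UFU'F')=\omega(\varphi\otimes\varphi'\otimes uu')+O(\delta^2).
\]

\textup{(ii)} If $\Psi$ is a combination, with smooth coefficients, of the functions $y_{ij}(a)$, $y_{ij}(b)$ and $(|\sigma|^2-1)^2$, then $\omega(\Psi)=O(\delta^2)$.
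\end{lem}

\begin{proof}
(i). Put $\tau(Z)=\Tr(Z(F\circ F'))$. We have
\[
\Tr([U,F][U',F'])=2\re\Tr(UFU'F')-2\re\Tr(U'UFF').
\]
There is a second identity with $F,F'$ interchanged, and this interchange does not alter $\re\Tr(UFU'F')$. Adding the two, we get
\[
\re\Tr(UFU'F')=\tau(U\circ U')+O(\delta^2).
\]

Call a bounded matrix $Z$ small if its products with $F$ and with $F'$, on either side, are $\approx0$. If $Z,Z'$ are small, then $\Tr(ZZ'FF')=\Tr(F'Z\cdot Z'F)$, so $\tau(ZZ')=O(\delta^2)$. If $w$ is a product of exponentials $e^{\mathrm i\xi\cdot\ell}$, then
\[
\Tr([w,Z]FF')=\Tr(ZF[F',w])+\Tr(F'Z[F,w]),
\]
so $\tau([w,Z])=O(\delta^2)$. The constants grow polynomially in the frequencies.

Let $w,w'$ be two such products, and let $\zeta$ be the sum of all their frequencies. By Lemma~\ref{lem_rough}, the matrices $[\ell_\alpha,\ell_\beta]w'$ and $w'w-e^{\mathrm i\zeta\cdot\ell}$ are small. Hence
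\[
\tau(w[\ell_\alpha,\ell_\beta]w')=\tau([\ell_\alpha,\ell_\beta]e^{\mathrm i\zeta\cdot\ell})+O(\delta^2).
\]
Add \eqref{eq_BCH} to the same formula with the two exponents interchanged. Under $\tau$, the commutator terms cancel up to $O(\delta^2)$. Therefore
\[
\tau\big(w(\widehat c\circ\widehat{c'})w'\big)=\tau\big(w\,\widehat{cc'}\,w'\big)+O(\delta^2).
\]
Repeating this, we get $\tau(U\circ U')=\tau(\widehat{uu'})+O(\delta^2)$, which is (i).

(ii). By separation of variables, we may take the coefficient to be $\varphi\otimes\varphi'\otimes c$. By (i), up to $O(\delta^2)$, the term with $y_{ij}(a)$ equals the real part of
\[
\sum_ah(a)\varphi(a)\Tr\big(\widehat c\,W_ay_{ij}(a)F'\big)=0 .
\]
The term with $y_{ij}(b)$ is treated in the same way. For the last term put $u=|\sigma|^2-1$. Up to $O(\delta^2)$, it equals $\re\Tr(\widehat uF\cdot\widehat{uc}F')$, and both factors are $\approx0$.
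\end{proof}

Let $I=[-\frac1{20},\frac1{20}]$. We write a line transversal to the hyperplane $u_1=0$ as $\{(u_1,p+u_1q)\}$, where $p,q\in\R^{d-1}$. Let $c(p,q)$ be real, smooth and supported in $|p|,|q|<\frac1{20}$. For $a_1\ne b_1$, let $c(a,b)$ be its value at the line through $a$ and $b$. Fix a smooth $\beta$ which vanishes near $0$ and equals $s^{1/4}$ near $s=1$. Fix a cut-off $\theta$ equal to $1$ on $\B_{1/4}$ and supported in $\B_{1/2}$. Put
\[
\mathbf c(\ell)=\beta(|\sigma|^2)\,c\big((\gamma_{j1}/\sigma_1)_{j\ge2},(\sigma_j/\sigma_1)_{j\ge2}\big),\quad \widetilde K=\theta K\widehat{\mathbf c},\quad\widetilde W(h)=\widetilde K^*h\widetilde K .
\]
The function $\mathbf c$, extended by zero, is smooth. A function of one variable is regarded as a function of the first coordinate.

\begin{lem}\label{lem_reduction}
Let $\phi,\phi_1,\phi_2$ be real, smooth and supported in $I$.

\textup{(i)} If $\int\phi=0$, then $\widetilde W(\phi)\approx0$.

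\textup{(ii)} If $\phi_1$ and $\phi_2$ have disjoint supports, then
\[
\Tr\big(\widetilde W(h\phi_1)\widetilde W(h'\phi_2)\big)=\sum_{a,b}|T_{ab}|^2c(a,b)^4\phi_1(a_1)\phi_2(b_1)h(a)h'(b)+O(\delta^2).
\]
\end{lem}

\begin{proof}
(i). Let $\phi_0$ be the compactly supported primitive of $\phi$. Over $I$, the lines in the support of $c$ lie in the interior of $\B_{1/4}$, where $\nabla\theta=0$. By Lemmas~\ref{lem_calculus} and \ref{lem_smooth},
\[
W(\theta^2\phi)\widehat{\mathbf c}\approx N(\theta^2\phi_0)\widehat{\mathbf c/\sigma_1}\approx0 .
\]

(ii). By Lemma~\ref{lem_second}(i), the difference of the trace and the sum is $\omega(\Psi)+O(\delta^2)$, where $\Psi$ is the product of $(\theta^2\phi_1)(a)(\theta^2\phi_2)(b)$ and
\[
\big(\mathbf c(\ell)^4-\beta(|\sigma|^2)^4c(a,b)^4\big)+\big(\beta(|\sigma|^2)^4-|\sigma|^2\big)c(a,b)^4 .
\]
The second summand is divisible by $(|\sigma|^2-1)^2$. Since $a_1\neq b_1$, the linear forms $y_{j1}(a),y_{j1}(b)$, $j\ge2$, are independent. The first summand vanishes on their common kernel. Now apply Hadamard's lemma and Lemma~\ref{lem_second}(ii).
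\end{proof}

Fix smooth probability densities $\chi_1,\chi_2$ on $I$ with disjoint supports, equal moments up to order $4$, and $\chi_1(0)>0$. For instance, normalise the positive and negative parts of a fifth finite difference of a narrow bump. Let $\chi=(\chi_1+\chi_2)/2$, and let $P_0=1,P_1,P_2$ be the common orthonormal polynomials of these densities. The kernel
\[
\psi(u,v)=\chi_1(u)\chi_2(v)\sum_{i=0}^2P_i(u)P_i(v)
\]
reproduces quadratic polynomials, and so
\begin{equation}\label{eq_moments}
\int\psi(u,v)(u-v)^n\,du=\int\psi(u,v)(u-v)^n\,dv=0,\qquad n=1,2 .
\end{equation}
Let $\nu$ be such that Lemma~\ref{lem_reduction}(i) holds with constant $C\|\phi\|_{C^\nu}$. Put
\begin{gather*}
\mathcal Q=\sum_{a,b}\psi(a_1,b_1)(f(a)-f(b))^2|\widetilde K_a\widetilde K_b^*|^2,\\
s=\|\widetilde W(f\chi P_2)\|_2,\qquad\eta=\sup_P\|\widetilde W(f\chi P)\|_2 .
\end{gather*}
The supremum is over real smooth $P$ with $\|P\|_{C^\nu(I)}\le1$ which are orthogonal in $L_2(\chi)$ to the quadratic polynomials.

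\begin{lem}\label{lem_line}
We have $\eta^2\le\mathcal Q+C\delta(s+\delta)$.
\end{lem}

\begin{proof}
In this proof we drop the tildes. Let $\Theta=W(\chi)$. By Lemma~\ref{lem_reduction}(i),
\begin{equation}\label{eq_flat}
W(\phi)\approx\Big(\int\phi\Big)\Theta
\end{equation}
for smooth $\phi$ supported in $I$. If $\pm F\le C\Theta$, then $w=2\int_0^\infty e^{-t\Theta}Fe^{-t\Theta}dt$ is Hermitian and $\|w\|\le C$. Diagonalising $\Theta$, we see that
\begin{equation}\label{eq_lyap}
w\circ\Theta=F,\qquad\|w\Theta\|_2\le2\|F\|_2,\qquad\Tr(w\Theta w\Theta)\le\|F\|_2^2 .
\end{equation}
Let $w_j$ correspond in this way to $F_j=W(f\chi P_j)$. We subtract from $f$ an affine function with matrix coefficients. Put
\begin{gather*}
r=fK-Kw_0-P_1Kw_1,\qquad S=r^*\chi r,\qquad H_j=\tfrac12[w_j,\Theta],\\
\epsilon^2=\Tr(S\Theta)+\|H_0\|_2^2+\|H_1\|_2^2+s^2+\eta^2,\qquad E=\delta(\epsilon+\delta),
\end{gather*}
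and write $r(P)=K^*\chi Pr$. By \eqref{eq_flat},
\begin{equation}\label{eq_res}
r(P_j)\approx H_j\quad(j=0,1),\qquad r(P)\approx W(f\chi P)\quad(P\perp P_0,P_1).
\end{equation}
In particular, $\|r(P)\|_2\le C(\epsilon+\delta)$ for each fixed smooth $P$. Expanding $S$, we get
\[
S=W(f^2\chi)-w_0\Theta w_0-w_1\Theta w_1+Z\le C\Theta+Z,\qquad\|Z\|_2\le C(\epsilon+\delta).
\]
Pairing this with $S\ge0$ gives $\|S\|_2\le C(\epsilon+\delta)$.

Next, we have
\[
(f(a)-f(b))K_aK_b^*=(P_1(a_1)-P_1(b_1))K_aw_1K_b^*+(r_aK_b^*-K_ar_b^*).
\]
Insert this in $\mathcal Q$. By \eqref{eq_moments}, the kernels $\psi(u,v)(u-v)^n$, $n=1,2$, are finite sums of products $\phi\otimes\phi'$ of mean zero multiples of $\chi$. So the square of the first summand contributes terms $\Tr(w_1W(\phi)w_1W(\phi'))=O(\delta^2)$. The mixed products contribute terms $\Tr(w_1r(P)W(\phi'))=O(E)$. The square of the second summand contributes
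\begin{multline*}
\sum_{i=0}^2\Big(\Tr\big(r^*\chi_1P_ir\,W(\chi_2P_i)\big)+\Tr\big(r^*\chi_2P_ir\,W(\chi_1P_i)\big)\\
-2\re\Tr\big(K^*\chi_1P_ir\,K^*\chi_2P_ir\big)\Big).
\end{multline*}
By \eqref{eq_flat} and the bound on $\|S\|_2$, the first two traces add up to $2\Tr(S\Theta)+O(E)$. Write $\chi_{1,2}=\chi(1\pm\varsigma)$, where $\varsigma$ is smooth and equals $\pm1$ on the two supports. The last trace equals $\Tr r(P_i)^2-\Tr r(\varsigma P_i)^2$, and $\varsigma P_i$ is orthogonal to the quadratic polynomials. The matrices $H_j$ are skew-Hermitian and the matrices $W(f\chi P)$ are Hermitian. Thus \eqref{eq_res} gives
\begin{equation}\label{eq_lower}
\mathcal Q\ge2\big(\Tr(S\Theta)+\|H_0\|_2^2+\|H_1\|_2^2-s^2\big)-CE .
\end{equation}

Let $P$ be as in the definition of $\eta$, and let $w$ correspond to $W(f\chi P)$. Expand
\[
0\le\|\chi^{1/2}(r-P_2Kw_2-PKw)\Theta^{1/2}\|_2^2
\]
by means of \eqref{eq_flat}, \eqref{eq_lyap} and \eqref{eq_res}, noting that $\int P^2\chi\le1$. Taking the supremum over $P$, we obtain
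\[
\Tr(S\Theta)\ge s^2+\eta^2-C_1E .
\]
Let $\kappa$ be the bracket in \eqref{eq_lower} plus $C_1E$. Then $\eta^2\le\kappa$ and $\epsilon^2\le2\kappa+2s^2$. Hence $2\kappa\le\mathcal Q+CE\le\mathcal Q+\kappa+C\delta(s+\delta)$, and the lemma follows.
\end{proof}

Fix a smooth $\zeta\ge0$ on $\R^{d-1}$, supported in $|p|<\frac1{20}$ and equal to $1$ near $0$. Fix $\varrho>0$ so small that $\zeta(p)=1$ for $|p|\le8\varrho$ and $\chi>0$ on $[-\varrho,\varrho]$.

\begin{lem}\label{lem_square}
Let $\Psi(a,\ell)$ be smooth and vanish for $a\notin\B_\varrho$. Suppose that its restriction $\Psi(a,n)$ to $\Sigma$ satisfies
\[
\int\Psi(a+rn,n)\,dr=\int r\,\Psi(a+rn,n)\,dr=0,\qquad a\in\R^d,\ n\in S^{d-1}.
\]
Then $W_1[\Psi]\approx0$ and $W_f[\Psi]\approx0$.
\end{lem}

\begin{proof}
For $v\in\R^{d-1}$, $|v|\le1$, we apply the preceding lemmas to
\[
c_v(p,q)=\zeta(q)\zeta(p)\zeta(2(p-v)).
\]
Double integrals below are taken with respect to $dm\,dv$. By \eqref{eq_finite}, $\iint s^2$ is finite.

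By Lemma~\ref{lem_reduction}(ii),
\[
\mathcal Q=\sum_{a,b}|X_{ab}|^2\Big(\frac{f(a)-f(b)}{|k|}\Big)^2|k|^4c_v(a,b)^4\psi(a_1,b_1)+O(\delta^2).
\]
The first two factors do not depend on the window. In line coordinates we have $da\,db=|k_1|^{d-1}da_1\,db_1\,dp\,dq$ and $|k|^2=k_1^2(1+|q|^2)$. By \eqref{eq_average}, the integral in $g$ of each summand is therefore a multiple of $\iint\psi(a_1,b_1)k_1^2\,da_1db_1=0$. Lemma~\ref{lem_line} yields
\begin{equation}\label{eq_eta}
\iint\eta^2\le C+C\Big(\iint s^2\Big)^{1/2}.
\end{equation}

To bound $s$, we compare two scales. Take smooth $\phi_1,\phi_2$ with disjoint supports in $[-\varrho,\varrho]$ and with the same moments of orders $0,1,2$ as $\chi P_2$. The functions $\phi_i^\sharp(u)=8\phi_i(2u)$ have these properties too. Let $f^\sharp=f-f(0,v)$ and
\begin{align*}
L&=\sum_{a,b}|T_{ab}|^2c_v(a,b)^4\phi_1(a_1)\phi_2(b_1)f(a)f(b),\\
L^\sharp&=\sum_{a,b}|T_{ab}|^2c_v(a,b)^4\phi^\sharp_1(a_1)\phi^\sharp_2(b_1)f^\sharp(a)f^\sharp(b).
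\end{align*}
The matrices $\widetilde W(f\phi_i)$ and $\widetilde W(f^\sharp\phi_i^\sharp)$ lie within $C(\eta+\delta)$ of $\widetilde W(f\chi P_2)$. By Lemma~\ref{lem_reduction}(ii),
\begin{equation}\label{eq_two}
|L-s^2|+|L^\sharp-s^2|\le C(\eta+\delta)(s+\eta+\delta).
\end{equation}
Let $L_0$ be defined as $L$, with $\zeta(q)\zeta(p)$ in place of $c_v$. Integration in $v$ gives
\[
\iint L=2^{1-d}\int\zeta^4\cdot\int L_0\,dm .
\]
Now rewrite $L^\sharp$ in the window $gg_v$, where $g_v(u)=(0,v)+u/2$. In that window the matrices $T_j$ and the function $f^\sharp$ are multiplied by $2$. So $L^\sharp$ equals $64/16=4$ times the sum $L$ of the new window, with $c_v$ replaced by $\zeta(q)\zeta(p)\zeta(v+p/2)$. By \eqref{eq_shift} and integration in $v$,
\[
\iint L^\sharp=4\cdot2^{1-d}\int\zeta^4\cdot\int L_0\,dm=4\iint L .
\]
With \eqref{eq_two}, this gives $\iint s^2\le C+C\iint\eta^2$. By \eqref{eq_eta}, $\iint(s^2+\eta^2)\le C$. We fix $v$ with $|v|\le\varrho$ and $\int(s^2+\eta^2)dm\le C$, and add $s+\eta$ to $\delta$. Then
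\begin{equation}\label{eq_one}
\widetilde W(\phi)\approx0,\qquad\widetilde W(f\phi)\approx0
\end{equation}
for every smooth $\phi$ supported in $[-\varrho,\varrho]$ with two vanishing moments.

Finally, by a partition of unity in $n$, we may assume that $\Psi|_\Sigma$ is supported in a small spherical cap. The arguments of this section apply with any unit vector as the first axis. So we may assume that the cap is given by $n_1>0$ and $|q|\le\varrho$. Then $c_v=1$ on all lines on which $\Psi$ does not vanish identically. Express $\Psi|_\Sigma$ in the coordinates $(a_1,p,q)$, and expand it in a Fourier series in $(p,q)$. On $\Sigma$ we obtain
\[
\Psi=\sum_\xi\theta(a)^2\phi_\xi(a_1)\,\mathbf c(\ell)^2u_\xi(\ell).
\]
Here the $\phi_\xi$ are as in \eqref{eq_one} and decay rapidly, while the derivatives of the smooth functions $u_\xi$ grow polynomially. By Lemma~\ref{lem_rough} and \eqref{eq_one},
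\[
W_h[\Psi]\approx\sum_\xi\widetilde W(h\phi_\xi)\widehat{u_\xi}\approx0,\qquad h\in\{1,f\}.\qedhere
\]
\end{proof}

\section{Proof of the trace estimate}\label{sec_trace}

In this section we write the sum from Theorem~\ref{matrix} as an integral of products of two factors, each of which is controlled by Lemma~\ref{lem_square}.

\begin{lem}\label{lem_final}
Assume \eqref{eq_norm}, and let $\Pi$ be a diagonal projection such that $\Pi X=X(1-\Pi)$. Then, in the original coordinates,
\[
\Big|\sum_{a,b}\Pi_{aa}|X_{ab}|^2(f(a)-f(b))\Big|\le C .
\]
\end{lem}

\begin{proof}
Take a non-zero smooth function $\Gamma\ge0$ supported in $(\varrho^2/4,\varrho^2)$, and put
\[
\kappa(u)=-\frac1\pi\int_\R\Gamma'(|u|^2+r^2)\,dr .
\]
This function is smooth, radial and supported in $\B_\varrho$. Its integral along a line at distance $y$ from the origin is $\Gamma(y^2)$, which is zero for $y\le\varrho/2$. By symmetry, its first moment along such a line vanishes too. Integration by parts shows that $\kappa<0$ on $\B_{\varrho/2}$. Take a non-zero smooth $\varphi\ge0$ supported in $\B_{\varrho/4}$. In each window put
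\[
\Lambda=\sum_{a,b}\Pi_{aa}|X_{ab}|^2\kappa(a)\sum_{i,j}k_ik_j\,\partial_i\partial_j\varphi(b)\,(f(a)-f(b)).
\]
Recall that $(f(a)-f(b))/|k|$ does not depend on the window, and note that $\int_0^\infty r\,\partial_r^2\varphi(u-rn)\,dr=\varphi(u)$. By \eqref{eq_average}, $\int\Lambda\,dm$ equals the sum in the statement, times a positive constant, times $\int\kappa\varphi\ne0$. So it suffices to prove that $\Lambda=O(\delta^2)$.

The symmetry $2\Pi-1$ anticommutes with the $T_j$. Hence it commutes with $R$ and anticommutes with every $\ell_\alpha$. In particular, $\Lambda$ is a difference of two terms
\[
\Tr(\Pi FM),\qquad F=W(h\kappa),\qquad M=\sum_{i,j}\sigma_iW(h'\partial_i\partial_j\varphi)\sigma_j,
\]
where $(h,h')$ is $(f,1)$ or $(1,f)$. On $\Sigma$, the norm $|\gamma|$ is the distance from the line to the origin. Let $c(\ell)$ be a real smooth function of $|\gamma|^2$, equal to $1$ for $|\gamma|\le\varrho/3$ and to $0$ for $|\gamma|\ge\varrho/2$. Since $c$ is even, $\widehat c$ commutes with $\Pi$. By Lemmas~\ref{lem_rough} and \ref{lem_square},
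\[
F\widehat c=W_h[\kappa c]\approx0,\qquad M\approx W_{h'}[(\sigma\cdot\nabla)^2\varphi]\approx0 .
\]
Write
\[
M=\widehat cM+(1-\widehat c)M\widehat c+(1-\widehat c)M(1-\widehat c).
\]
The first two summands contribute $O(\delta^2)$ to $\Tr(\Pi FM)$.

For the third, put $U_i=(1-\widehat c)\sigma_i$. Take smooth cut-offs $\theta_1$ and $\theta_2$, equal to $1$ on the supports of $\kappa$ and $\varphi$, and supported in $\B_{1/2}$ and $\B_{\varrho/3}$ respectively. By the Cauchy--Schwarz inequality, the contribution is at most a constant times
\[
\sum_i\sum_{a,b}\theta_1(a)^2\theta_2(b)^2|K_aU_iK_b^*|^2=\sum_i\Tr\big(U_i^*W(\theta_1^2)U_iW(\theta_2^2)\big).
\]
The function $(1-c)\theta_2$ vanishes on $\Sigma$, so $U_iW(\theta_2^2)\approx0$. Also $[U_i^*,W(\theta_1^2)]\approx0$, and $U_i^*U_i$ is a Jordan polynomial. By Lemma~\ref{lem_second}(i), taken with both Lipschitz functions equal to $1$, the $i$-th trace is
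\[
\re\Tr\big(U_i^*U_iW(\theta_1^2)W(\theta_2^2)\big)+O(\delta^2)=\omega\big(\theta_1^2\otimes\theta_2^2\otimes\sigma_i^2(1-c)^2\big)+O(\delta^2).
\]
By Hadamard's lemma, $(1-c)\theta_2(b)$ is a combination of the $y_{ij}(b)$ and $|\sigma|^2-1$. Thus its square is a combination of the $y_{ij}(b)$ and $(|\sigma|^2-1)^2$. By Lemma~\ref{lem_second}(ii), the last expression is $O(\delta^2)$, as required.
\end{proof}

\end{document}
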